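\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Hypersymplectic Liouville Domains and Tight Contact Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hypersymplectic structure on a $4$-manifold is a linear $2$-sphere of
symplectic forms. By the recent solution of Donaldson's conjecture, the
only closed manifolds with such a structure are the $4$-torus and the K3
surface. We show that this rigidity breaks down for manifolds with convex
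boundary. Every spin $4$-dimensional $2$-handlebody carries a linear
$2$-sphere of Liouville forms, once its framings have been lowered by
sufficiently large even integers. In particular, all finitely presented
groups occur as fundamental groups.

On the boundary we obtain linear spheres of tight contact forms on
hyperbolic $3$-manifolds, as well as positive loops of contactomorphisms
for the corresponding contact structures. The main tool is a $2$-handle
built from Weierstrass data.
\end{abstract}

\maketitle

\section{Introduction}
The structures studied in this paper are triples of differential forms. We
regard a triple $\omega=(\omega_1,\omega_2,\omega_3)$ as a form with values
in~$\R^3$, and for $v\in\R^3$ we write
$\omega_v=v_1\omega_1+v_2\omega_2+v_3\omega_3$. All manifolds are oriented.

\begin{definition}
A triple $\omega$ of closed $2$-forms on a $4$-manifold is
{\bf hypersymplectic} if $\omega_v\wedge\omega_v>0$ for all $v\neq0$.
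A triple $\alpha$ of $1$-forms on a $3$-manifold is a {\bf contact sphere}
if $\alpha_v\wedge d\alpha_v>0$ for all $v\neq0$.
\end{definition}

If $\alpha$ is a contact sphere on~$M$, then $d(e^t\alpha)$ is
hypersymplectic on the cone $\R\times M$, and $\partial_t$ is a Liouville
vector field for all three forms, see~\cite{gego09}. So contact spheres
are the natural convex boundaries for hypersymplectic manifolds.

\begin{definition}
A {\bf hyper-Liouville domain} is a compact, connected $4$-manifold $X$
with a triple $\lambda$ of $1$-forms such that $d\lambda$ is
hypersymplectic and $\lambda$ restricts to a contact sphere on
$\partial X$, with the boundary orientation.
\end{definition}

Equivalently, $(X,\lambda_v)$ is a Liouville domain for every $v\neq0$.
The basic example is the unit ball in the quaternions. The following
results suggest that further examples should be scarce.

\begin{theorem}
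\label{thm:old}
{\rm (a)} {\rm (\cite{open26})} A closed, connected hypersymplectic
$4$-manifold is diffeomorphic to $T^4$ or the K3 surface, and the triple
can be deformed to a hyperk\"ahler one.

{\rm (b)} {\rm (Geiges--Gonzalo \cite{gego95,gego09})} If $M$ is a closed,
connected $3$-manifold and $d(e^t\alpha)$ is a hyperk\"ahler triple on
$\R\times M$, then $M$ is a left-quotient of $\SU(2)$, and the metric is
flat.
\end{theorem}

Part (a), which is quoted here for comparison only, answers a question of
Donaldson~\cite{dona06}. See \cite{fiya20} for the background and
\cite{fhy25} for the circle-invariant case. Hyperk\"ahler $4$-manifolds
that are merely asymptotic to a cone are known as well: by
Kronheimer~\cite{kron89}, they are diffeomorphic to the minimal
resolutions of the singularities $\C^2/\Gamma$ with $\Gamma\subset\SU(2)$.

This raises the analogue of Donaldson's question for convex boundaries.
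To what extent does a hypersymplectic structure with a conical end
restrict the topology of a $4$-manifold? Here the question is already open
for the end itself. Every closed, orientable $3$-manifold carries a linear
{\em circle} of contact forms~\cite{gego97}. But the closed $3$-manifolds
with a contact sphere that we know of from the literature are the
left-quotients of $\SU(2)$, the manifold $S^1\times S^2$, and connected
sums of these, cf.\ \cite{gego97,zess05}. None of them is aspherical.

For tight contact structures there is a genuine obstruction. A contact
sphere provides a section of the evaluation map from the space of contact
structures to the $2$-sphere of cooriented planes at a point.
Mu\~noz-Ech\'aniz~\cite{muno24} showed that no such section exists unless
the contact invariant in monopole Floer homology lies in the image of the
$U$-map. Fern\'andez and Mu\~noz-Ech\'aniz~\cite{femu22} used this
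obstruction to find exotic contact Dehn twists.

We shall prove that hyper-Liouville domains are nevertheless abundant.
They satisfy an existence theorem of the kind found by Eliashberg
\cite{elia90} and Gompf \cite{gomp98} for Stein surfaces. The proof is by
handle attachment, as in those papers and in Weinstein's~\cite{wein91}.
The core of a $2$-handle cannot be Lagrangian for all the forms $\omega_v$,
so the usual model is not available. Our handles are attached along knots
that are Legendrian for a circle of the contact forms and transverse for
all the others. (For a single symplectic form, handles along transverse
knots were introduced by Gay~\cite{gay02}.) The Gau{\ss} map of the core
covers the $2$-sphere many times, and this is what makes a tube around it
convex for all $v$ at once.

\section{Statement of results}
By a {\bf $2$-handlebody} we mean a compact, connected $4$-manifold $W$
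with a decomposition into handles of index at most~$2$. If there are $l$
handles of index~$2$, we write $W(n_1,\dots,n_l)$ for the handlebody
obtained by lowering the framing of the $j$th one by~$2n_j$.

\begin{theorem}
\label{thm:main}
Let $W$ be a spin $2$-handlebody. There is an integer $n_0$ such that
$W(n_1,\dots,n_l)$ admits the structure of a hyper-Liouville domain
whenever $n_1,\dots,n_l\geq n_0$. The three forms may be assumed to have
the same Liouville vector field near the boundary.
\end{theorem}

The proof is completed in Section~\ref{section:poly}.

\begin{remark}
The spin condition is necessary, since a hypersymplectic triple
trivialises the bundle $\Lambda^+$, and $w_2(\Lambda^+)=w_2(X)$. Some
condition on the framings is needed, too. For instance, $S^2\times D^2$ is
not a symplectic filling of its boundary~\cite{elia90b}.
\end{remark}

Any finite, connected $2$-complex is homotopy equivalent to a
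$2$-handlebody. Changing framings does not affect the homotopy type, and
by adjusting their parities one can make the handlebody spin. Hence:

\begin{corollary}
Every finite, connected $2$-complex is homotopy equivalent to a
hyper-Liouville domain. In particular, every finitely presented group is
the fundamental group of such a domain.\qed
\end{corollary}

Now let $W$ be the $4$-ball with one $0$-framed $2$-handle. Fillable
contact structures are tight \cite{elia90b}, and all but finitely many
surgeries on a hyperbolic knot are hyperbolic~\cite{thur79}. This gives
the next corollary.

\begin{corollary}
\label{cor:knot}
For every knot in $S^3$ and all sufficiently large $n$, the result of
$(-2n)$-surgery carries a contact sphere whose contact structures are
Liouville fillable. In particular, there are tight contact spheres on
infinitely many closed hyperbolic $3$-manifolds.\qed
\end{corollary}

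By Theorem~\ref{thm:old}(b), the fillings of these hyperbolic manifolds
have no hyperk\"ahler structure with a conical end. So both assertions in
Theorem~\ref{thm:old}(a) fail in the convex setting. For disc bundles over
surfaces we give an explicit range of Euler numbers in
Section~\ref{section:ansatz}.

A loop $g_\varphi$ of contactomorphisms of $(M,\ker\alpha_v)$ is called
{\bf positive} if $\alpha_v(\partial_\varphi g_\varphi)>0$ everywhere.
Such loops are the obstruction to ordering the contactomorphism group in
the sense of Eliashberg and Polterovich~\cite{elpo00}. The familiar tight
examples come from periodic Reeb flows and from subcritical Stein
fillings~\cite{ekp06,hesh24}; in dimension $3$ these live on Seifert
manifolds and on connected sums of copies of $S^1\times S^2$. To our
knowledge, the following are the first tight examples on hyperbolic
manifolds.

\begin{theorem}
\label{thm:loop}
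Each contact structure in a contact sphere on a closed, connected
$3$-manifold admits a positive loop of contactomorphisms, of infinite
order in the fundamental group of the contactomorphism group. In
particular, there are Liouville fillable contact structures on infinitely
many closed hyperbolic $3$-manifolds that admit positive loops.
\end{theorem}

This is proved in Section~\ref{section:loops}. As the loops are not
contractible, the theorem makes no statement about the orderability of the
universal cover of the contactomorphism group.

\begin{remark}
For the contact structures on the boundaries in Theorem~\ref{thm:main},
the evaluation map mentioned in the introduction has a section, so the
obstruction class of \cite[Section~3.2]{femu22} vanishes. By
\cite[Proposition~3.1]{femu22}, the squared contact Dehn twist along the
boundary of a Darboux ball is therefore contact isotopic to the identity,
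relative to that ball.
\end{remark}

\section{Conical ends and straight knots}
\label{section:ends}
All our conditions on triples are open, since it suffices to test them on
unit vectors~$v$, and they are invariant under constant linear
automorphisms of~$\R^3$. A contact sphere is a coframe, and it remains a
contact sphere when multiplied by a positive function.

We shall twice use a {\bf logarithmic cut-off}. For any $\delta>0$ there
is a smooth function $\kappa\colon[0,\infty)\to[0,1]$, equal to $1$
near~$0$ and supported in $[0,\delta)$, with $|t\kappa'(t)|\leq\delta$.
This is the device behind Gromov's local flexibility lemma,
see~\cite{baha22}.

The first lemma adapts to triples Eliashberg's passage from weak to strong
fillings~\cite{elia91}.

\begin{lemma}
\label{lem:end}
Let $X$ be a compact, connected $4$-manifold with boundary $M$, and
$\lambda$ a triple of $1$-forms with $d\lambda$ hypersymplectic. Suppose
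that $\alpha$ is a contact sphere on $M$ with
$\alpha_v\wedge d\lambda_v|_{TM}>0$ for all $v\neq0$. Let $\alpha'$ be
homotopic to $\alpha$ through contact spheres. Then $X$ carries a
hyper-Liouville structure equal to $e^t\alpha'$ on a collar
$(-\varepsilon,0]\times M$.
\end{lemma}

\begin{proof}
A family $\lambda^t$ of triples on $M$, read as a triple on $\R\times M$,
has hypersymplectic differential if and only if
\begin{equation}
\label{eqn:path}
\dot\lambda^t_v\wedge d\lambda^t_v>0\quad\text{for all }v\neq0.
\end{equation}
Attach $[0,\infty)\times M$ to $X$ and extend $\lambda$ slightly
beyond~$M$. After subtracting the differential of a function vanishing on
$M$, we may assume that near $t=0$ the triple $\lambda$ has no
$dt$-component. So it is given there by a family $\lambda^t$
satisfying~(\ref{eqn:path}).

Set $\gamma=\lambda^0-\alpha$ and $\sigma^t=e^t\alpha+\chi(t-T)\gamma$,
where $\chi$ is a fixed function equal to $1$ on $(-\infty,0]$ and to $0$
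on $[1,\infty)$. For $0\leq t\leq T$ we have
\[ \dot\sigma^t_v\wedge d\sigma^t_v=
e^t\alpha_v\wedge\bigl((e^t-1)\,d\alpha_v+d\lambda^0_v\bigr)>0 .\]
For $t\geq T$ the left-hand side equals
$e^{2t}\alpha_v\wedge d\alpha_v+O(e^t)$, which is positive if $T$ is large.

As $\lambda^t-\sigma^t=O(t)$, the family
$\sigma^t+\kappa(t)(\lambda^t-\sigma^t)$ has, for $0\leq t\leq\delta$,
exterior derivative $d\lambda^0+O(\delta)$ and $t$-derivative
$\kappa\dot\lambda^0+(1-\kappa)\dot\sigma^0+O(\delta)$. Thus it satisfies
(\ref{eqn:path}) for $\delta$ small, and it joins $\lambda$ smoothly
to~$\sigma$.

For $t\geq T+1$ we have reached $e^t\alpha$. If $\alpha^\tau$ is a smooth
homotopy from $\alpha$ to $\alpha'$, we continue with
$e^t\alpha^{\tau(t)}$, which satisfies (\ref{eqn:path}) provided $\tau$
varies slowly. Finally, cut off the end at a large value $t=T'$ and
multiply all forms by $e^{-T'}$.
\end{proof}

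Next we single out the knots along which handles will be attached.

\begin{definition}
Let $\alpha$ be a contact sphere on $M$. A knot $K\subset M$ is
{\bf straight} if $\alpha(TK)$ is contained in a fixed line
$\ell\subset\R^3$. Its {\bf natural framing} is the trivialisation of the
normal bundle given by $\alpha\colon TM|_K/TK\to\R^3/\ell$.
\end{definition}

On $S^1\times\C$, with coordinates $\varphi\in\R/2\pi\Z$ and
$w=x_1+\bi x_2=re^{\bi y}$, consider the triple $\alpha^0$ defined by
\begin{equation}
\label{eqn:model}
\alpha^0_1+\bi\alpha^0_2=dw+\bi w\,d\varphi,\qquad
\alpha^0_3=r^2\,dy-d\varphi .
\end{equation}
Along $\{w=0\}$ we have
\[ \alpha^0_v\wedge d\alpha^0_v=(v_1^2+v_2^2+2v_3^2)\,
\alpha^0_1\wedge\alpha^0_2\wedge\alpha^0_3 .\]
So near this circle $\alpha^0$ is a contact sphere for the orientation
$-dx_1\wedge dx_2\wedge d\varphi$. The circle is straight, and its natural
framing is given by the curves $\{w=\text{const}\}$.

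\begin{lemma}
\label{lem:normal}
Let $K$ be a straight knot for $\alpha$, and $V$ a neighbourhood of~$K$.
After a linear automorphism of $\R^3$, and a homotopy of contact spheres
supported in $V$ and stationary at the points of $K$, we have
$\alpha=\alpha^0$ in suitable tubular coordinates near~$K$.
\end{lemma}

\begin{proof}
By a linear automorphism we arrange that $\ell$ is the third axis, that
$\alpha_1\wedge\alpha_2\wedge\alpha_3>0$, and that
$|\int_K\alpha_3|=2\pi$. Parametrise $K$ so that
$\alpha_3|_{TK}=-d\varphi$. Choose tubular coordinates for which
$\partial_{x_1},\partial_{x_2}$ are, along $K$, the first two vectors of
the frame dual to~$\alpha$. Then $\alpha-\alpha^0=O(r)$, and both triples
are contact spheres for the same orientation.

For $\tau\in[0,1]$, the triple $\alpha+\tau\kappa(r)(\alpha^0-\alpha)$
equals $\alpha+O(\delta)$ on $\{r\leq\delta\}$, and its differential is
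$(1-\tau\kappa)\,d\alpha+\tau\kappa\,d\alpha^0+O(\delta)$. Since
$\alpha_v\wedge d\alpha_v$ and $\alpha_v\wedge d\alpha_v^0$ are both
positive along $K$, this is a homotopy of contact spheres for $\delta$
small.
\end{proof}

\section{A Weierstrass ansatz}
\label{section:ansatz}
It is convenient to postpone the question of exactness.

\begin{definition}
Let $\lambda$ be a triple of $1$-forms and $\mu$ a triple of closed
$2$-forms on a $4$-manifold with boundary. The pair $(\lambda,\mu)$ is
{\bf admissible} if $\omega=d\lambda+\mu$ is hypersymplectic, the
restriction $\alpha$ of $\lambda$ to the boundary is a contact sphere, and
$\alpha_v\wedge\omega_v>0$ on the boundary for all $v\neq0$.
\end{definition}

If the manifold is compact and $\mu=d\gamma$ is exact, then
Lemma~\ref{lem:end} applies to $\lambda+\gamma$ and~$\alpha$, and we obtain
a hyper-Liouville domain. For a disc bundle over a piece of a surface,
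`boundary' will refer to the circle bundle only.

Let $A,B$ be holomorphic functions without common zeros on a domain
$D\subset\C$, with coordinate $z$ and Euclidean area form $\nu_0$. As in
the Weierstrass representation of minimal surfaces, set $N=|A|^2+|B|^2$ and
define $f\colon D\to\C^3$ and $u\colon D\to S^2$ by
\[ f=\bigl(A^2-B^2,\,-\bi(A^2+B^2),\,-2AB\bigr),\]
\[ u_1+\bi u_2=\frac{2A\overline{B}}{N},\qquad
u_3=\frac{|A|^2-|B|^2}{N}.\]
The real and imaginary parts of $f$ have length $N$ and are orthogonal to
each other and to~$u$. The Gau{\ss} map $u$ is weakly conformal, with
stretching factor $2|AB'-A'B|/N$. With $v^\perp=v-u_vu$ we therefore have
\begin{equation}
\label{eqn:norms}
|f_v|=N\,|v^\perp|,\qquad |du_v|=\frac{2|AB'-A'B|}{N}\,|v^\perp| .
\end{equation}

Given a smooth function $P\colon D\to\R^+$, define on $D\times\C$, with
fibre coordinate $w=re^{\bi y}$,
\[ R=P|w|,\qquad \eta=dy+{*d}\log P .\]
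Here $*$ is the Hodge star of $D$. By a {\bf profile} with threshold
$R_1>0$ we mean a smooth function $\psi(R)\leq R$ that is a positive
multiple of $R^2$ near~$0$, has $\psi'>0$ for $R>0$, and equals $R$ for
$R\geq R_1$. Then $\psi(R)\eta$ is smooth across $\{w=0\}$.

\begin{proposition}
\label{prop:ansatz}
Suppose that
\begin{equation}
\label{eqn:conditions}
\Delta\log P>0\qquad\text{and}\qquad 2P\,|AB'-A'B|<N^2 .
\end{equation}
Let $\psi$ be a profile with threshold $R_1$, let $R_0\geq R_1$ be a smooth
function on $D$, and let $\nu$ be any positive area form on~$D$. Then
\[ \lambda=\re(wf\,dz)+\psi(R)\,u\,\eta,\qquad \mu=u\,\nu \]
is an admissible pair on the disc bundle $\{R\leq R_0\}$, with its complex
orientation.
\end{proposition}

\begin{proof}
Fix $v\neq0$. At points of $\{w=0\}$, the form $\omega_v$ is the sum of
$\re(f_v\,dw\wedge dz)$ and $u_v$ times a positive $(1,1)$-form. By
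(\ref{eqn:norms}), the functions $f_v$ and $u_v$ have no common zero, so
$\omega_v^2>0$ there.

On $\{w\neq0\}$ write $wf_v\,dz=\theta+\bi\theta'$ and $\rho=\log R$. The
form $d\rho+\bi\eta$ differs from $dw/w$ by a multiple of $dz$. Hence
$d\theta=d\rho\wedge\theta-\eta\wedge\theta'$, and
\[ \omega_v=d\rho\wedge(\theta+R\psi'u_v\eta)
-\eta\wedge(\theta'+\psi\,du_v)+u_v(\psi\,d\eta+\nu),\]
where $d\eta=(\Delta\log P)\,\nu_0$ is a positive area form on~$D$. It
follows that
\begin{equation}
\label{eqn:square}
\tfrac12\,\omega_v^2=d\rho\wedge\eta\wedge
\Bigl(\theta\wedge(\theta'+\psi\,du_v)
+R\psi'u_v^2\,(\psi\,d\eta+\nu)\Bigr).
\end{equation}
From $\theta\wedge\theta'=|wf_v|^2\nu_0$, the inequality $\psi\leq P|w|$,
and (\ref{eqn:norms}) we get
\begin{equation}
\label{eqn:estimate}
\theta\wedge(\theta'+\psi\,du_v)\geq
|w|^2\,|v^\perp|^2\,\bigl(N^2-2P|AB'-A'B|\bigr)\,\nu_0 .
\end{equation}
So both summands in (\ref{eqn:square}) are non-negative. The first is
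positive if $v^\perp\neq0$, and the second if $u_v\neq0$.

On the boundary, which is oriented by $\eta\wedge\nu_0$, we have $\psi=R$
and $\psi'=1$. Thus $\alpha_v=\theta+Ru_v\eta$, and
\[ \alpha_v\wedge d\alpha_v=\eta\wedge
\Bigl(\theta\wedge(\theta'+R\,du_v)+R^2u_v^2\,d\eta\Bigr).\]
This is positive by (\ref{eqn:estimate}). Finally,
$\alpha_v\wedge\mu_v=Ru_v^2\,\eta\wedge\nu\geq0$.
\end{proof}

As a first application we describe explicit examples.

\begin{corollary}
Let $\Sigma$ be a closed Riemann surface of genus $g$ with a meromorphic
function of degree $n\geq\max(g,1)$. Then the disc bundle over $\Sigma$ of
Euler number $2g-2-2n$ is a hyper-Liouville domain.
\end{corollary}

\begin{proof}
Write the function as $B/A$, with sections $A,B$ of a line bundle $E$ of
degree~$n$. The expression $wf\,dz$ is globally defined on the total space
of $L=K_\Sigma\otimes E^{-2}$. As $L$ has negative degree, it carries a
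Hermitian norm $R=P|w|$ with $\Delta\log P>0$. The second condition in
(\ref{eqn:conditions}) holds after multiplying this norm by a small
constant. Since $u$ is onto, we can choose $\nu$ with $\int_\Sigma u\nu=0$,
and then $\mu$ is exact.
\end{proof}

\section{Attaching a $2$-handle}
\label{section:handle}
This section is devoted to the following statement.

\begin{proposition}
\label{prop:handle}
Let $X$ be a hyper-Liouville domain with boundary $(M,\alpha)$, let
$K\subset M$ be a straight knot, and $V$ a neighbourhood of~$K$. Let $X_n$
be obtained by attaching a $2$-handle along $K$, with framing $2n+1$ less
than the natural one. If $n$ exceeds a bound depending only on $K$ and
$\alpha|_V$, then $X_n$ is a hyper-Liouville domain whose boundary contact
sphere coincides with $\alpha$ on $M\setminus V$.
\end{proposition}

The plan is to draw out a long tube over $K$ in the conical end of $X$, to
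bring the forms on this tube into the shape of
Proposition~\ref{prop:ansatz} with constant Gau{\ss} map, and to close off
the tube using a Gau{\ss} map of degree~$n$.

\subsection{The tube}
By Lemmas \ref{lem:normal} and~\ref{lem:end} we may assume that $\alpha$ is
given by (\ref{eqn:model}) on a solid torus $\{|w_0|<r_0\}\subset V$, where
$r_0<1$ and the transverse coordinate is now called $w_0$, and that
$\lambda$ extends by $e^t\alpha$ over $X\cup([0,\infty)\times M)$. (The
linear automorphism of Lemma~\ref{lem:normal} is undone at the end of the
proof.) Over the solid torus we introduce the complex coordinates
\[ \zeta=s+\bi\varphi,\quad\text{with } s=-t,\qquad\text{and}\qquad
w=re^{\bi y}=e^tw_0 .\]
They induce the given orientation, and
\[ \lambda_1+\bi\lambda_2=w\,d\zeta+dw,\qquad
\lambda_3=e^sr^2\,dy-e^{-s}\,d\varphi .\]

Set $s_0=\log(r_0/2)<0$. Choose a smooth function $F\geq0$ on
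$M\setminus K$ that vanishes outside the solid torus, equals $-\log|w_0|$
for $|w_0|\leq r_0/2$, and is less than $-s_0$ elsewhere. Set $F=\infty$
on~$K$. On the boundary of $X\cup\{0\leq t\leq F\}$, the triple $\lambda$
induces the contact sphere $e^F\alpha$. This manifold is the union of a
compact piece and the tube
\[ \{s\leq s_0,\ |w|\leq1\} .\]
All further modifications take place on this tube. Its boundary is
oriented by $dy\wedge ds\wedge d\varphi$.

Notice that a triple with $\omega_1+\bi\omega_2=dw\wedge d\zeta$ is
hypersymplectic whenever $\omega_3$ is closed and has positive
$(1,1)$-part.

\subsection{Removing the term $dw$}
Let $c(s)$ be a non-decreasing function equal to $1$ near $s_0$ and to $0$
for $s\leq s_0-1$. Set
\[ k=e^{-2s}\geq1,\qquad g=\frac{c+(2c-1)k}{1+ck} .\]
Then $-k\leq g\leq1$, with $g=1$ where $c=1$, and $g=-k$ where $c=0$. Let
$a(s)>0$ be the solution of $a'=ga$ that equals $e^s$ near~$s_0$, and put
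$b=-ka$. We replace $\lambda$ on the tube by
\begin{equation}
\label{eqn:neck}
\lambda_1+\bi\lambda_2=w\,d\zeta+d(cw),\qquad
\lambda_3=ar^2\,dy+b\,d\varphi .
\end{equation}
Near $s=s_0$ nothing has changed. We claim that $(\lambda,0)$ is
admissible.

We still have $\omega_1+\bi\omega_2=dw\wedge d\zeta$, and
\[ \omega_3=2a\,dr\wedge r\,dy+a'r\,ds\wedge r\,dy+b'\,ds\wedge d\varphi .\]
The $(1,1)$-part of this form is positive if $8ab'>(a'r)^2$. Since
$b'=ka(2-g)$ and $r\leq1$, it suffices that $8k(2-g)>g^2$. This holds for
all $g\in[-k,1]$.

On $\{r=1\}$ write $(v_1-\bi v_2)e^{\bi y}=p+\bi q$. Then
\begin{align*}
\alpha_v&=p(1+c')\,ds-q\,(d\varphi+c\,dy)+v_3(a\,dy+b\,d\varphi),\\
d\alpha_v&=-dy\wedge(q\,ds+p\,d\varphi)+v_3\,ds\wedge(a'\,dy+b'\,d\varphi).
\end{align*}
So the coefficient of $dy\wedge ds\wedge d\varphi$ in
$\alpha_v\wedge d\alpha_v$ is
\[ (1+c')p^2+q^2-(b-a'+cb')\,qv_3+(ab'-a'b)\,v_3^2 .\]
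Our choice of $g$ gives $b-a'+cb'=-ca$, and $ab'-a'b=2ka^2$. As $c'\geq0$
and $c^2<8k$, this quadratic form is positive definite, which proves the
claim.

\subsection{Passing to Weierstrass form}
For $s\leq s_0-1$ we have $(\log a)'=-k$. So here $\lambda_3$ restricts on
$\{r=1\}$ to $a\eta$, where
\[ \eta=dy+{*d}\log a .\]
Choose a profile $\psi$ with threshold $R_1$, where $2R_1$ is the minimum of
$a$ on $[s_0-4,s_0-1]$. Over this interval, the form $\psi(ar)\eta$ has the
same restriction to the boundary as~$\lambda_3$. The differentials of both
forms are positive on the fibres $\{\zeta=\text{const}\}$.

Using a cut-off function of $s$, we interpolate convexly over
$[s_0-3,s_0-2]$, so that $\lambda_3=\psi(ar)\eta$ for
$s_0-4\leq s\leq s_0-3$. This does not change $\alpha$, and $d\lambda_3$
remains positive on the fibres. Now set
\[ \mu=(0,0,\nu),\qquad \nu=\beta(s)\,ds\wedge d\varphi,\]
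where $\beta\geq0$ vanishes for $s\geq s_0-1$ and is large on
$[s_0-4,s_0-2]$. Then $d\lambda_3+\nu$ has positive $(1,1)$-part for all
$s\in[s_0-4,s_0]$. On the support of $\beta$ the forms $\alpha_1,\alpha_2$
have no $dy$-component, so
\[ \alpha_v\wedge\mu_v=v_3^2\,a\,dy\wedge\nu\geq0 .\]
Thus $(\lambda,\mu)$ is admissible. We discard the part $\{s<s_0-4\}$ of
the tube.

Let $k_0=k(s_0-4)$, a number that depends only on $r_0$. Fix any integer
$n>k_0$, and set
\[ m=2n+1,\qquad z=e^\zeta,\qquad \tilde w=z^{-m}w .\]
Let $D$ be the disc $\{|z|\leq e^{s_0-3}\}$, and $C\subset D$ the annulus
$\{s_0-4\leq s\leq s_0-3\}$. Over $C$ we have
$w\,d\zeta=\tilde wz^{2n}\,dz$ and $a|w|=P_0|\tilde w|$, with $P_0=a|z|^m$.
Moreover, $\eta=d\arg\tilde w+{*d}\log P_0$. So over $C$, in the
coordinates $(z,\tilde w)$, our pair $(\lambda,\mu)$ is the one of
Proposition~\ref{prop:ansatz} for the data
\[ A=z^n,\quad B=0,\quad P_0,\quad \psi,\quad \nu .\]

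\subsection{Closing the tube}
These data do not extend over $D$, because $A$ and $B$ have a common zero.
We are going to replace $B$ by a small constant. Since $n>k_0$, there is a
real number $h$ with
\begin{equation}
\label{eqn:h}
n+1<h<m-k_0 .
\end{equation}
On $C$, the function $\log(P_0|z|^{-h})$ of $s$ has first derivative
$m-k-h>0$ and second derivative $2k>0$. Extend its first derivative to
$(-\infty,s_0-3]$ as a function with positive derivative, equal to a
positive multiple of $e^{2s}$ for $s\ll0$. By integration we obtain a
smooth function $G>0$ on $D$ with $\Delta\log G>0$ and $G=P_0|z|^{-h}$
on~$C$. Extend $\nu|_C$ to a positive area form on~$D$.

For small $\varrho>0$ set
\[ Q=(|z|^2+\varrho^2)^{h/2}\,G,\qquad
\varepsilon=\varepsilon_0\,\varrho^{m-h},\]
and consider on $D$ the data
\begin{equation}
\label{eqn:data}
A=z^n,\quad B=\varrho^n,\quad P=\varepsilon Q,\quad
R\mapsto\varepsilon\psi(R/\varepsilon),\quad \varepsilon\nu .
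\end{equation}
Clearly $\Delta\log P>0$. With $x=|z|/\varrho$, and since $m+2n-1=4n$, the
second condition in (\ref{eqn:conditions}) reads
\[ 2n\varepsilon_0\,G\,(1+x^2)^{h/2}x^{n-1}<(1+x^{2n})^2 .\]
We have $h+n-1<4n$, so this holds for all $x\geq0$ if the constant
$\varepsilon_0>0$ is small enough, independently of~$\varrho$.

Let $(\lambda^\varrho,\mu^\varrho)$ be the pair defined by
(\ref{eqn:data}), with its third components divided by~$\varepsilon$.
Explicitly, with $\eta_Q=d\arg\tilde w+{*d}\log Q$ and $i=1,2$,
\begin{align*}
\lambda_i^\varrho&=\re(\tilde wf_i\,dz)
+\varepsilon\,\psi(Q|\tilde w|)\,u_i\,\eta_Q,
&\mu_i^\varrho&=\varepsilon u_i\nu,\\
\lambda_3^\varrho&=-2\varepsilon^{-1}\varrho^n\re(\tilde wz^n\,dz)
+\psi(Q|\tilde w|)\,u_3\,\eta_Q,
&\mu_3^\varrho&=u_3\nu .
\end{align*}
On $C$ we have $Q|z|^{-m}\geq a\geq2R_1$. Extend $Q|z|^{-m}$ from $C$ to a
function $R_0\geq R_1$ on~$D$. By Proposition~\ref{prop:ansatz}, the pair
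$(\lambda^\varrho,\mu^\varrho)$ is admissible on the disc bundle
\[ H=\{Q|\tilde w|\leq R_0\}\subset D\times\C .\]
Over $C$ this bundle coincides with our tube $\{|w|\leq1\}$.

Now let $\varrho\to0$. By (\ref{eqn:h}), both $\varepsilon$ and
$\varepsilon^{-1}\varrho^n=\varepsilon_0^{-1}\varrho^{h-n-1}$ tend to zero.
On $C$ we have $Q\to P_0$, $u\to(0,0,1)$ and
$(f_1,f_2)\to(z^{2n},-\bi z^{2n})$, with all derivatives. So over $C$ the
pair $(\lambda^\varrho,\mu^\varrho)$ converges smoothly to $(\lambda,\mu)$.
Interpolate between the two pairs over $C$ by a fixed cut-off function
of~$s$. The interpolated $2$-forms are closed, being pulled back from a
surface. Since admissibility is an open condition, the result is
admissible for $\varrho$ small. We fix such a $\varrho$, with
$2\varrho<e^{s_0-4}$.

We have constructed an admissible pair, again written $(\lambda,\mu)$, on
the compact manifold obtained by gluing in~$H$. This manifold is $X$ with a
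$2$-handle attached along~$K$. The framing is given by the curves on which
$\tilde w$ is constant, that is, $y=m\varphi+\text{const}$. As $M$ is
oriented by $-dx_1\wedge dx_2\wedge d\varphi$, it is $m$ less than the
natural framing. So the manifold is~$X_n$.

\subsection{Exactness}
The triple $\mu$ is pulled back from a compactly supported form on the open
disc $\{|z|<e^{s_0}\}$. Over $\{|z|<2\varrho\}$, where our pair is given by
Proposition~\ref{prop:ansatz}, we are free to add to $\nu$ any compactly
supported form $\nu'\geq0$. The image of this small disc under $u$ contains
a closed hemisphere in its interior. Hence the vectors $\int u\nu'$ form a
convex cone that is not contained in any half-space, and this cone must be
all of~$\R^3$.

We can therefore arrange that the integral of $\mu$ over
$\{|z|<e^{s_0}\}$ vanishes. Then $\mu$ has a compactly supported primitive
on this disc, so it is exact on~$X_n$. Lemma~\ref{lem:end} now yields a
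hyper-Liouville structure on $X_n$ whose boundary contact sphere is the
restriction of~$\lambda$. Outside $V$ this equals $\alpha$, and
Proposition~\ref{prop:handle} is proved.\qed

\section{Polyhedra in flat $4$-manifolds}
\label{section:poly}
It remains to find enough straight knots. They will be the boundaries of
flat triangles.

On $\R^4$ we have the standard hyperk\"ahler triple
\[ \omega_i=dx_0\wedge dx_i+dx_j\wedge dx_k,\]
with $(i,j,k)$ a cyclic permutation of $(1,2,3)$. Under an element of
$\SO(4)$ this triple changes by an element of $\SO(3)$. Let $U$ be a
$4$-manifold with an orientation-preserving immersion into $\R^4$. We pull
back $\omega$ and the Euclidean structure to~$U$. Let $\Delta\subset U$ be
a finite, connected simplicial $2$-complex, embedded with affine
simplices. The normal bundle of a triangle has a {\bf flat framing} by
constant vector fields.

\begin{proposition}
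\label{prop:skeleton}
The $1$-skeleton of $\Delta$ has a smooth regular neighbourhood $X_0$ that
is a hyper-Liouville domain, with the following property. Each triangle
$\tau$ of $\Delta$ meets $\partial X_0$ transversely in a straight knot
$K_\tau$, and the natural framing of $K_\tau$ differs from the flat framing
by~$\pm1$.
\end{proposition}

\begin{proof}
For each vertex $p$ choose a function $N_p\geq0$ on $\R^4$, positively
homogeneous of degree~$1$, as follows. In a conical neighbourhood of the
direction of each edge at $p$ it equals the distance from the
corresponding ray, and off these rays it is smooth and positive. For small
$\varepsilon$, let $X_0$ be given by $\{N_p(x-p)\leq\varepsilon\}$ near each
vertex~$p$, and by the round tubes of radius $\varepsilon$ along the
remainder of the edges.

Near $p$ and along the edges at $p$, the vector field $\frac12(x-p)$ points
transversely out of~$X_0$. It is a Liouville field for each $\omega_v$. So
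the primitive
\[ \lambda^p=\tfrac12\,\omega(x-p,\,\cdot\,) \]
of $\omega$ induces a contact sphere on this part of $\partial X_0$.

Consider an edge from $p$ to $p'=p+Le$, with $e$ a unit vector. After a
rigid motion we may take $p=0$ and $e=\partial_{x_0}$. With
$\xi=\omega(e,x-p)=(x_1,x_2,x_3)$ we have
$\lambda^{p'}=\lambda^p-\frac L2\,d\xi$. Along the edge we set
\[ \lambda=\lambda^p-d\bigl(c(x_0)\,\xi\bigr),\]
where $c$ is non-decreasing, equal to $0$ for $x_0\leq L/3$ and to $L/2$
for $x_0\geq2L/3$. This defines a global primitive $\lambda$ of $\omega$
on~$X_0$. Let $\sigma$ be the area form of the sphere
$\{|\xi|=\varepsilon\}$. The boundary of the tube is oriented by
$-dx_0\wedge\sigma$, and on this boundary
\[ \omega_v=dx_0\wedge d\xi_v+\varepsilon^{-1}\xi_v\,\sigma,\qquad
-d(c\,\xi_v)\wedge\omega_v=-\varepsilon^{-1}c'\xi_v^2\,dx_0\wedge\sigma
\geq0 .\]
Hence $\lambda_v\wedge d\lambda_v\geq\lambda_v^p\wedge\omega_v>0$ there, and
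$(X_0,\lambda)$ is a hyper-Liouville domain.

Now let $\tau$ be a triangle, parallel to the plane $\Pi\subset\R^4$. For
$\varepsilon$ small, $K_\tau=\tau\cap\partial X_0$ is a simple closed curve
running along the three sides of~$\tau$. The restriction of $\omega$ to
$\Pi$ takes values in a line $\ell\subset\R^3$. The vectors $x-p$ and $e$
that enter the definition of $\lambda$ along $K_\tau$ lie in~$\Pi$. So
$\lambda(\Pi)\subset\ell$, and $K_\tau$ is straight.

The expressions $Y=\frac12(x-p)-c(x_0)e$ along the three sides fit together
to a vector field $Y$ along $K_\tau$. It is tangent to $\tau$ and
transverse to $\partial X_0$. In particular, $\tau$ is transverse to
$\partial X_0$, and the normal bundle of $K_\tau$ in $\partial X_0$ is
identified with $\R^4/\Pi\cong\Pi^\perp$. For $Z\in\Pi^\perp$ we have
$\lambda(Z)=\omega(Y,Z)$. Under suitable identifications of the three
planes with $\C$, the pairing
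\[ \omega\colon\Pi\times\Pi^\perp\longrightarrow\R^3/\ell \]
is complex multiplication. Being transverse to a simple closed curve in the
plane, $Y$ makes exactly one turn along~$K_\tau$. So the natural framing
makes one turn relative to the flat one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use standard facts about smooth triangulations \cite{munk66} and regular
neighbourhoods~\cite{rosa72}. The union of the $0$- and $1$-handles of $W$
is a mapping cylinder over a graph~$\Gamma$. Extend the core of the $j$th
$2$-handle along this mapping cylinder to an open $2$-cell~$e_j$. Then $W$
is a regular neighbourhood of the polyhedron
\[ \Delta=\Gamma\cup e_1\cup\dots\cup e_l,\]
and the discs normal to $e_j$ are parallel to the cocore of the $j$th
handle.

Since $W$ is spin and has the homotopy type of a $2$-complex, it is
parallelisable. By Hirsch~\cite{hirs61} it admits an
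orientation-preserving immersion into $\R^4$, which we approximate by a
piecewise linear immersion. Triangulate $W$ so that this immersion is
affine on simplices and $\Gamma$, $\Delta$ are subcomplexes. Let $U$ be the
interior of $W$, with the smooth and Euclidean structure pulled back
from~$\R^4$. This smooth structure is compatible with the triangulation.

Let $X_0\subset U$ be as in Proposition~\ref{prop:skeleton}. The knots
$K_\tau$ are disjoint, and we fix disjoint neighbourhoods of them.
Attaching a $2$-handle along each $K_\tau$ with the flat framing produces a
regular neighbourhood of $\Delta$, hence a manifold PL homeomorphic
to~$W$. The handles of the triangles in the closure of $e_j$ correspond to
subsets $D_\tau\times D^2$ of the $j$th handle $D^2\times D^2$ of $W$, for
disjoint discs $D_\tau\subset D^2$. Lowering their framings by $2n_\tau$
amounts to regluing these pieces of the disc bundle over~$D^2$. This lowers
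the framing of the $j$th handle by $2n_j$, where $n_j$ is the sum of the
respective~$n_\tau$.

Now apply Proposition~\ref{prop:handle} to the knots $K_\tau$, one after
the other. No step changes the contact sphere near the remaining knots, so
the bounds in that proposition are independent of the earlier choices. As
the natural and the flat framing differ by $\pm1$, we can realise any
sufficiently large values of the $n_\tau$, and hence any sufficiently large
values of $n_1,\dots,n_l$.

The result is a hyper-Liouville domain PL homeomorphic to
$W(n_1,\dots,n_l)$. In dimension $4$, PL homeomorphic smooth manifolds are
diffeomorphic \cite{cerf68,hima74}. The last assertion of the theorem
follows from Lemma~\ref{lem:end}.
\end{proof}

\section{Positive loops}
\label{section:loops}
The proof of Theorem~\ref{thm:loop} is an instance of the relation between
curvature and holonomy in contact fibre bundles, see
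Lerman~\cite{lerm04}. For the standard contact spheres on $S^{4n+3}$, this
holonomy was used by Casals and Presas \cite{capr14} to study the Reeb
flow.

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Let $\alpha$ be a contact sphere on~$M$. The map $(x,v)\mapsto\alpha_v(x)$
identifies $M\times S^2$ with the unit cotangent bundle of the metric
$\alpha_1^2+\alpha_2^2+\alpha_3^2$. So the tautological form
$\Theta=\sum_iv_i\alpha_i$ is a contact form on $M\times S^2$.

Choose polar coordinates $v(r,\varphi)$ on $S^2$, with $r\in[0,\pi]$, such
that the given contact structure is $\ker\alpha_S$ for the pole
$S=v(\pi,\cdot)$. Write $N=v(0,\cdot)$ for the other pole. Gray stability
along the meridians yields diffeomorphisms $P_{r,\varphi}$ of $M$, depending
smoothly on the parameters, with
\[ P_{0,\varphi}=\mathrm{id},\qquad
P_{r,\varphi}^*\alpha_{v(r,\varphi)}=F\alpha_N,\qquad
\alpha_{v(r,\varphi)}(\partial_rP_{r,\varphi})=0,\]
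where $F>0$. So for $\Phi(x,r,\varphi)=(P_{r,\varphi}(x),v(r,\varphi))$ we
have
\[ \Phi^*\Theta=F\,(\alpha_N+H\,d\varphi),\qquad\text{where}\quad
FH=\alpha_{v(r,\varphi)}(\partial_\varphi P_{r,\varphi}) .\]
For $0<r<\pi$ the map $\Phi$ is a local diffeomorphism. Hence
\[ (\alpha_N+H\,d\varphi)\wedge(d\alpha_N+dH\wedge d\varphi)^2
=2\,\partial_rH\;\alpha_N\wedge d\alpha_N\wedge dr\wedge d\varphi \]
does not vanish there. As $H=0$ for $r=0$, it follows that $H$ is nowhere
zero for $r=\pi$. Thus
\[ g_\varphi=P_{\pi,\varphi}\circ P_{\pi,0}^{-1} \]
is a loop of contactomorphisms of $\ker\alpha_S$ that is positive, possibly
after reversing~$\varphi$.

Fix a non-zero vector $Z\in\ker\alpha_N$ at some point of~$M$. Then
\[ \alpha\bigl(TP_{r,\varphi}(Z)\bigr)\in v(r,\varphi)^\perp
=T_{v(r,\varphi)}S^2 \]
defines a nowhere zero vector field on $S^2\setminus\{S\}$, whose index at
$S$ must be~$2$. With $Z'=TP_{\pi,0}(Z)$, the map
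$g\mapsto\alpha(Tg(Z'))$ from the contactomorphism group to the punctured
plane $S^\perp\setminus\{0\}$ therefore sends our loop to one of winding
number~$\pm2$. So the loop has infinite order.

The statement about hyperbolic manifolds now follows from
Corollary~\ref{cor:knot}.
\end{proof}

\end{document}
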